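\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp curvature bounds]{Embedded minimal surfaces of fixed genus in a $3$-manifold; Sharp curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Fix a closed Riemannian $3$-manifold $M$. In the series \cite{CM1}--\cite{CM5}, Colding and Minicozzi described how closed embedded minimal surfaces of one fixed genus can degenerate in $M$. When $M$ has positive Ricci curvature they cannot degenerate at all: Choi and Schoen \cite{CS} showed that the second fundamental form $A$ is bounded by a constant depending only on $M$ and the genus. Their proof takes a limit with the genus held fixed, so it does not say how large this constant is. To our knowledge, no bound for it as a function of the genus was known.

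We determine its order of growth. Let $\iota(\Sigma)$ be the normal injectivity radius of $\Sigma$, that is, the radius of its largest embedded tubular neighborhood.

\begin{Thm}\label{t:main}
Let $M^3$ be closed with positive Ricci curvature. There exists $C=C(M)$ so that every closed embedded minimal surface $\Sigma\subset M$ of genus $g$ satisfies
\[
\sup_\Sigma |A|\le e^{C(g+1)}\qquad\text{and}\qquad \iota(\Sigma)\ge e^{-C(g+1)} .
\]
\end{Thm}

Both bounds are sharp up to the value of $C$. For each large $m$, Kapouleas and Yang \cite{KY} constructed an embedded minimal surface of genus $m^2+1$ in the round $\mathbf S^3$. It consists of two copies of the Clifford torus joined by $m^2$ catenoidal necks, each with waist comparable to $m^{-1}e^{-m^2/4\pi}$. On these surfaces $\sup|A|\ge e^{cg}$.

In an arbitrary $3$-manifold, the next theorem shows that for surfaces of bounded area only a stable minimal surface can make the exponential bound fail. We call a closed minimal surface $\Gamma$ \emph{stable} if
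\begin{equation}\label{e:stable}
\int_\Gamma \big(|A|^2+\Ric(\nn,\nn)\big)\,\zeta^2\le\int_\Gamma|\nabla\zeta|^2
\end{equation}
for all functions $\zeta$. When $\Gamma$ is one-sided, this says that its two-sided cover is stable.

\begin{Thm}\label{t:general}
Let $M^3$ be any closed Riemannian manifold. Let $\Sigma_j\subset M$ be closed embedded minimal surfaces of genus $g_j$ and uniformly bounded area. If
\[
\frac{\log\big(1/\iota(\Sigma_j)\big)}{g_j+1}\to\infty ,
\]
then the Hausdorff limit of a subsequence contains a smooth closed embedded stable minimal surface.

In particular, if $M$ contains no such stable surface, then the bounds of Theorem \ref{t:main} hold for all surfaces of area at most $A_0$, with $C=C(M,A_0)$.
\end{Thm}

For bounded genus, Theorem \ref{t:general} follows from the compactness theory of Choi--Schoen, Anderson and White, \cite{CS}, \cite{An}, \cite{Wh}, where convergence is smooth off a finite set. Here the genus may go to infinity and the curvature may blow up on a dense subset of the limit. The examples of \cite{KY} show that $g_j+1$ cannot be replaced by a function of slower growth.

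Theorem \ref{t:main} also controls the conformal structure, and it gives an effective version of the compactness theorem for bounded index of \cite{CKM}:

\begin{Cor}\label{c:main}
Let $M^3$ be closed with positive Ricci curvature. There exist $c,C>0$ so that the following hold for every orientable closed embedded minimal surface $\Sigma\subset M$ of genus $g$.
\begin{enumerate}
\item If $g\ge2$, then every closed geodesic of the hyperbolic metric conformal to $\Sigma$ has length at least $c/g$.
\item If $\Sigma$ is two-sided, then $\sup_\Sigma|A|\le e^{C\Ind(\Sigma)}$, where $\Ind$ is the Morse index.
\end{enumerate}
\end{Cor}

The same examples show that these rates are sharp. Their necks have modulus comparable to $g$, and their index is at most $Cg$ by \cite{EM}.

All of these results rest on one a priori estimate, valid in every $M$. Fix a small constant $r_0=r_0(M)$. For $x\in\Sigma$, let $w(x)$ be the largest $s\in(0,r_0]$ such that $s\,|A|(x)\le 1/10$ and
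\begin{equation}\label{e:balls}
\Sigma\cap B_s\big(\exp_x(s\,\nn)\big)=\Sigma\cap B_s\big(\exp_x(-s\,\nn)\big)=\emptyset .
\end{equation}
We call $w$ the \emph{inscribed radius}. It is small where $\Sigma$ is highly curved and where two sheets are close together. By definition,
\begin{equation}\label{e:wbounds}
|A|\le \frac1{10\,w}\qquad\text{and}\qquad \iota(\Sigma)\ge\min_\Sigma w .
\end{equation}

\begin{Thm}\label{t:energy}
There exists $C=C(M)$ so that, on every closed embedded minimal surface $\Sigma\subset M$, the function $w$ is $C$-Lipschitz and
\[
\int_\Sigma|\nabla\log w|^2\le C\int_\Sigma\big(1+|A|^2\big).
\]
\end{Thm}

The example to keep in mind is a catenoid of waist $\tau$. At distance $r\gg\tau$ from its axis, $w$ is comparable to $\tau\log(r/\tau)$. The energy of $\log w$ therefore stays bounded, no matter how many scales the neck runs through. It is essential that \eqref{e:balls} involves both sides: the balls on the side containing the axis have radius about $r^2/\tau$.

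Theorem \ref{t:energy} plays the role that the extension theorem for multi-valued graphs plays in \cite{CM1}. That theorem says that, in an embedded minimal disk, a spiral which forms on a small scale continues out to a definite scale. We will show, for any topology, that if $w$ is exponentially small in the total curvature at one point, then it is very small on a set of definite area. On this set $\Sigma$ has a second sheet nearby, except at necks whose total capacity is small. The set is therefore almost stable, and this is impossible when the Ricci curvature is positive.

Two ingredients have a history. The two-point computation in Proposition \ref{p:pde} comes from the work of Andrews \cite{Ad} and Brendle \cite{B1}, \cite{B2} on the inscribed radius. The inequality for the distance between sheets in Lemma \ref{l:distance} is a form of Frankel's argument \cite{Fr}; cf.\ \cite{CM7}. The new points are the regularity of $\Sigma$ on the scale of $w$, the resulting energy estimate, and its use in place of a compactness argument.

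Two questions are left open. We do not find the best constant in the exponent, even in $\mathbf S^3$. Also, unlike the results of \cite{CM1}--\cite{CM5}, Theorem \ref{t:general} assumes an area bound.

The paper has three parts. Part \ref{p:one} studies the inscribed radius and proves Theorem \ref{t:energy}. Part \ref{p:two} shows that a pair of very close sheets extends to a set of definite area. Part \ref{p:three} proves Theorems \ref{t:main} and \ref{t:general} and Corollary \ref{c:main}. The standard facts that we use are stated in the appendix.

Throughout, $\Sigma\subset M$ is a closed connected embedded minimal surface with local unit normal $\nn$. If $\Sigma$ is not orientable, its genus is defined by $\chi(\Sigma)=2-2g$. Open extrinsic and intrinsic balls are denoted by $B_s(x)$ and $\cB_s(x)$, and $\cT_s(Z)$ is the intrinsic $s$-neighborhood of $Z\subset\Sigma$. The operators $\nabla$ and $\Delta$ are those of $\Sigma$. Unless we say otherwise, $c$ and $C$ are positive constants that depend only on $M$.

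For $s\le r_0$, the ball $B_{10s}(x)$, scaled by $1/s$ and written in normal coordinates, has a metric within $Cs^2$ of the Euclidean one in $C^{10}$. We take $r_0\le1$ so small that this error is small. Finally, set
\[
E=E(\Sigma)=\int_\Sigma\big(1+|A|^2\big).
\]
The monotonicity formula, the Gauss equation and the Gauss--Bonnet theorem give
\begin{equation}\label{e:E}
c\le E\le C\Area(\Sigma)+8\pi g .
\end{equation}

\setcounter{part}{0}
\numberwithin{section}{part}
\renewcommand{\thepart}{\Roman{part}}

\part{The inscribed radius}\label{p:one}

In this part we prove Theorem \ref{t:energy}. We first show that $\Sigma$ is regular on the scale of $w$. We then show that $\sqrt w$ is a supersolution of a linear equation whose potential is integrable with a bound in terms of $E$.

\section{Regularity between two tangent balls}

The next result assumes no bound on area or topology. The superharmonic function in its proof is modeled on the function $\log r-x_3^2$ of \cite{CKMR}.

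\begin{Pro}\label{p:reg}
There exists $c_1>0$ so that the following holds. If $x\in\Sigma$ and $s=w(x)$, then $\Sigma\cap B_{2c_1s}(x)$ is a single graph over a domain in $T_x\Sigma$, with small gradient. On this graph,
\[
|A|\le\frac1{4s}\qquad\text{and}\qquad s^2\,|\nabla A|+s^3\,|\nabla^2A|\le C .
\]
\end{Pro}

\begin{proof}
Scale so that $s=1$. Take normal coordinates at $x$ with $\partial_3=\nn(x)$, and let $\rho$ be the distance to $x$ in $M$. We will show that the area ratio of $\Sigma$ is close to one on a ball of definite size.

By \eqref{e:balls},
\begin{equation}\label{e:pinch}
|x_3|\le2\rho^2\qquad\text{on }\Sigma\cap B_{1/2}(x).
\end{equation}
Minimality gives $|\Delta x_3|\le C$ and $|\Delta\rho^2-4|\le C\rho^2$. Let $\nabla^\perp\rho$ be the normal part of the ambient gradient of $\rho$, and set $q=|\nabla^\perp\rho|^2/\rho^2$.

The ambient gradients of $\rho$ and $x_3$ have inner product $x_3/\rho$, which is at most $2\rho$ in absolute value. Splitting them into tangential and normal parts gives $|\nabla^\perp\rho|\le2|\nabla x_3|+C\rho$. Consequently,
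\begin{equation}\label{e:q}
q\le8\,\frac{|\nabla x_3|^2}{\rho^2}+C\qquad\text{and}\qquad \Delta\log\rho\le2q+C .
\end{equation}
Using \eqref{e:pinch} again,
\[
\Delta\frac{x_3^2}{\rho^2}\ \ge\ 2\,\frac{|\nabla x_3|^2}{\rho^2}-16\,\frac{|\nabla x_3|}{\rho}-C\ \ge\ \frac{|\nabla x_3|^2}{\rho^2}-C .
\]
Hence, for a large fixed $K$, the function $F=x_3^2/\rho^2+K\rho^2$ satisfies $0\le F\le C\rho^2$ and $\Delta F\ge c\,(q+1)$. By \eqref{e:q}, for all large $L$ the function $v=\log\rho-LF$ satisfies
\begin{equation}\label{e:super}
\Delta v\le-c\,L\,q\qquad\text{on }\Sigma\cap B_{1/2}(x)\setminus\{x\}.
\end{equation}

Choose $\sigma=\sigma(L)\le1/L$ so that $\log\rho-1\le v\le\log\rho$ on $\Sigma\cap B_{2\sigma}(x)$. Fix a regular value $\tau\in(\log\sigma-2,\log\sigma-1)$ of $v$. The set $\Omega=\{v<\tau\}\cap B_\sigma(x)$ has compact closure in $B_\sigma(x)$ and contains $\Sigma\cap B_{\sigma/10}(x)$.

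The outward flux of $\nabla v$ through $\partial\Omega$ is nonnegative. Since $\Sigma$ is smooth at $x$, the flux through small circles about $x$ tends to $2\pi$. The divergence theorem and \eqref{e:super} thus give $\int_\Omega q\le C/L$. By the monotonicity identity, with $r=\sigma/10$,
\[
\frac{\Area(\Sigma\cap B_r(x))}{\pi r^2}\le e^{Cr^2}\Big(1+\frac1\pi\int_{\Sigma\cap B_r(x)}q\Big)\le1+\frac CL .
\]
Now fix $L$ large. Allard's theorem \cite{Al} and elliptic estimates show that $\Sigma$ is a single graph in a ball of definite size about $x$, with bounds on $A$ and its derivatives. Since $|A|(x)\le1/10$, we get $|A|\le1/4$ after decreasing the radius.
\end{proof}

\begin{Cor}\label{c:lip}
The function $w$ is $C$-Lipschitz on $\Sigma$. Moreover, suppose that $w(x)<r_0$ and $w(x)|A|(x)<1/10$. Then one of the two balls in \eqref{e:balls}, with $s=w(x)$, has on its boundary a point $y\in\Sigma$ with $\dist_M(x,y)\ge c_1w(x)$.
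\end{Cor}

\begin{proof}
Scale so that $w(x)=1$ and set $G=\Sigma\cap B_{2c_1}(x)$. We may take $c_1$ small. Since $|A|\le1/4$ on $G$, a closed ball of radius at most $2$ that is tangent to $G$ at a point $x'\in B_{c_1}(x)$ meets $G$ only at $x'$.

If the second claim failed, then both closed unit balls would miss the compact set $\Sigma\setminus G$. Slightly larger balls would then satisfy \eqref{e:balls}, contradicting the definition of $w(x)$.

For the first claim, let $1/2\le\sigma\le1$. Each ball of radius $\sigma$ tangent at $x$ lies in the corresponding unit ball. Away from $x$ the two spheres separate at a linear rate in $1-\sigma$. Hence the smaller ball has distance at least $c(1-\sigma)$ from $\Sigma\setminus G$.

Moving the point of tangency a small distance $\delta$, to $x'$, moves the center by at most $C\delta$. Also $|A|(x')\le1/10+C\delta$. It follows that $w(x')\ge1-C\delta$. In the original scale,
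\[
w(x')\ge w(x)-C\dist_\Sigma(x,x')
\]
whenever $\dist_\Sigma(x,x')\le c\,w(x)$. After increasing $C$, this is trivial for all other $x'$.
\end{proof}

\section{A differential inequality}

We say that a continuous function $v$ satisfies $\Delta v\le Pv$ \emph{in the barrier sense} if the following holds at each point $x$. There is a smooth function $\bar v\ge v$ near $x$, with $\bar v(x)=v(x)$ and $\Delta\bar v(x)\le P(x)v(x)$.

\begin{Pro}\label{p:pde}
In the barrier sense, $\Delta\sqrt w\le C\,(1+|A|^2)\sqrt w$.
\end{Pro}

\begin{proof}
Fix $x$ and set $s=w(x)$. We will find a smooth $\bar w\ge w$ with $\bar w(x)=s$ whose square root satisfies the inequality at $x$.

If $s=r_0$, take $\bar w=r_0$. If $s|A|(x)=1/10$, take $\bar w=1/(10|A|)$. In this second case Proposition \ref{p:reg} gives $|\nabla\bar w|\le C$ and $|\nabla^2\bar w|\le C/s$ at $x$. Hence
\[
\Delta\sqrt{\bar w}\le Cs^{-3/2}\le C|A|^2\sqrt s .
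\]

In the remaining case, let $y$ be given by Corollary \ref{c:lip}, and let $\nn$ point into the ball that touches $y$. Scale so that this ball has radius one. Given an isometry $R:T_x\Sigma\to T_y\Sigma$, define a map $x'\mapsto y(x')$ near $x$ by
\[
y\big(\exp^\Sigma_xv\big)=\exp^\Sigma_y(Rv).
\]
Let $\bar w(x')$ be the radius of the ball that is tangent to $\Sigma$ at $x'$, on the side of $\nn$, and whose boundary passes through $y(x')$. Since $\dist_M(x,y)\ge c_1$, the implicit function theorem shows that $\bar w$ is smooth. Any larger ball contains $y(x')$, so $w\le\bar w$, with equality at $x$.

Suppose first that the metric is Euclidean, and put $\xi=y(x')-x'$. Then
\begin{equation}\label{e:def}
\tfrac12|\xi|^2=\bar w\,\langle\nn,\xi\rangle .
\end{equation}
Both $T_x\Sigma$ and $T_y\Sigma$ are tangent to the sphere, so we can take $R$ to be the reflection in the plane $(y-x)^\perp$. Let $e_1,e_2$ be principal directions at $x$. Use subscripts for derivatives in these directions, so that $\nn_i=-\lambda_ie_i$. At $x$, set
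\[
p=\langle\nn,\xi\rangle=\tfrac12|\xi|^2\qquad\text{and}\qquad a_i=\langle\xi,e_i\rangle .
\]
There we have
\[
\xi_i=Re_i-e_i=-\frac{a_i}{p}\,\xi,\qquad \Delta\xi=0,\qquad \Delta\nn=-|A|^2\,\nn .
\]
The last two identities use minimality. Differentiating \eqref{e:def} once gives
\begin{equation}\label{e:first}
p\,\bar w_i=-(1-\lambda_i)\,a_i .
\end{equation}
Taking the Laplacian of \eqref{e:def} gives
\[
\frac2p\sum_ia_i^2=p\,\Delta\bar w-2\sum_i(1+\lambda_i)\,a_i\bar w_i-p\,|A|^2+\frac2p\sum_i\lambda_ia_i^2 .
\]
Eliminating $a_i$ by \eqref{e:first}, we arrive at
\begin{equation}\label{e:second}
\Delta\bar w=|A|^2-2\sum_i\frac{\lambda_i}{1-\lambda_i}\,\bar w_i^2 .
\end{equation}

We claim that in $M$, equation \eqref{e:second} holds up to an error of at most $Cs^2$. The numbers $\bar w_i(x)$ and $\Delta\bar w(x)$ depend smoothly on the rescaled metric, on $R$, on the $3$-jet of $\Sigma$ at $x$, and on its $2$-jet at $y$. These jets are uniformly bounded. At $x$ this is Proposition \ref{p:reg}. At $y$ it holds because $\Sigma$ is minimal and is touched from one side by a unit ball.

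The calculation above used only two things: that a unit sphere is tangent to $\Sigma$ at $x$ and $y$, and that the mean curvature satisfies $H(x)=H(y)=0$ and $\nabla H(x)=0$. The rescaled metric is within $Cs^2$ of the Euclidean one. So these relations hold for the Euclidean metric up to errors of size $Cs^2$, and $R$ can be chosen within $Cs^2$ of the reflection. This gives the claim.

Since $|\lambda_i|\le1/10$, we conclude that at $x$
\[
\Delta\sqrt{\bar w}=\tfrac12\,\Delta\bar w-\tfrac14\,|\nabla\bar w|^2\le\tfrac12\,|A|^2+Cs^2 .
\]
Scaling back gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy}]
The Lipschitz bound is Corollary \ref{c:lip}. For the integral bound, apply \eqref{e:logint} to $v=\sqrt w$, using Proposition \ref{p:pde}.
\end{proof}

\part{Extending a pair of close sheets}\label{p:two}

Set
\[
u=\log(r_0/w)\ge0\qquad\text{and}\qquad\Lambda=\max_\Sigma u .
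\]
By \eqref{e:wbounds}, our goal is to bound $\Lambda$. The main result of this part is that when $\Lambda$ is large compared with $E$, the inscribed radius is small on a set of definite area.

\begin{Thm}\label{t:extend}
There exist $a_0,C_1>0$ so that if $\Lambda\ge C_1E$, then
\[
\Area\{u>\Lambda/2\}\ge a_0 .
\]
\end{Thm}

The idea is that $u$ has to fall by a fixed fraction of $\Lambda$ in passing from the scale $e^{-\Lambda}$ to the unit scale. In two dimensions this costs energy comparable to $\Lambda^2/\Lambda=\Lambda$, and Theorem \ref{t:energy} provides only $CE$. After the proof, we locate the second sheet on most of this set.

\section{Proof of Theorem \ref{t:extend}}

\begin{proof}
Let $a_0$ be the constant in \eqref{e:iso}, and set $V(\ell)=\Area\{u>\ell\}$. Suppose that $V(\Lambda/2)<a_0$. By \eqref{e:E}, we may assume that $\Lambda>4$.

Since $w$ is Lipschitz, $u\ge\Lambda-1$ on an intrinsic ball of radius $c\,r_0e^{-\Lambda}$ about a maximum point of $u$. Therefore
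\begin{equation}\label{e:seed}
V(3\Lambda/4)\ge c\,e^{-2\Lambda}.
\end{equation}
Put $J(\ell)=\int_{\{u=\ell\}}|\nabla u|$. For almost every $\ell\in(\Lambda/2,3\Lambda/4)$, the isoperimetric inequality \eqref{e:iso}, the Cauchy--Schwarz inequality and the coarea formula give
\[
c\,V(\ell)\le\operatorname{Length}\{u=\ell\}^2\le-V'(\ell)\,J(\ell).
\]
Integrating and using \eqref{e:seed},
\[
\int_{\Lambda/2}^{3\Lambda/4}\frac{d\ell}{J(\ell)}\le C\log\frac{V(\Lambda/2)}{V(3\Lambda/4)}\le C\Lambda .
\]
On the other hand, $\int J(\ell)\,d\ell=\int_\Sigma|\nabla u|^2\le CE$ by Theorem \ref{t:energy}. The Cauchy--Schwarz inequality now gives $(\Lambda/4)^2\le C\Lambda E$. Thus $\Lambda\le CE$, which is a contradiction if $C_1$ is large.
\end{proof}

\section{Finding the second sheet}\label{s:second}

Assume in this section that $\Lambda\ge C_2E$, where $C_2\ge C_1$ is a large constant. In particular $\Lambda$ is large, by \eqref{e:E}. We will use two small scales and a cutoff function:
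\begin{equation}\label{e:scales}
t=r_0\,e^{-\Lambda/4},\qquad s=t^{1/4},\qquad \phi=\min\big\{1,\ (4u/\Lambda-1)_+\big\}.
\end{equation}
The function $\phi$ is supported in $\{w\le t\}$. By Theorems \ref{t:energy} and \ref{t:extend},
\begin{equation}\label{e:phi}
\Area\{\phi=1\}\ge a_0\qquad\text{and}\qquad\int_\Sigma|\nabla\phi|^2\le\frac{CE}{\Lambda^2}.
\end{equation}
Note also that
\begin{equation}\label{e:small}
\log(1/s)\ge\Lambda/16\qquad\text{and}\qquad E\,s\le\Lambda\,e^{-\Lambda/16}.
\end{equation}

\begin{Lem}\label{l:Z}
There is a set $Z\subset\Sigma$ of at most $CE$ points with the following properties.
\begin{enumerate}
\item If $\dist_\Sigma(x,Z)\ge2s$, then $|A|\le1/s$ on $\cB_{s/2}(x)$.
\item If in addition $w(x)<2t$, then there is a point $y\in\Sigma\setminus\cB_{s/4}(x)$ with $\dist_M(x,y)<4t$.
\item $\Area(\cT_\rho(Z))\le CE\rho^2$ for every $\rho>0$.
\end{enumerate}
\end{Lem}

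\begin{proof}
Let $\epsilon_0$ be the constant in \eqref{e:eps}. Take a maximal collection of disjoint balls $\cB_s(z)$, each with $\int_{\cB_s(z)}|A|^2\ge\epsilon_0$, and let $Z$ be the set of centers. Then $\#Z\le E/\epsilon_0$. If $\dist_\Sigma(x,Z)\ge2s$, then $\cB_s(x)$ misses all of these balls. Maximality and \eqref{e:eps} give (1).

In the situation of (2), we have $w(x)<r_0$ and $w(x)|A|(x)\le2t/s<1/10$. Corollary \ref{c:lip} gives a point $y\ne x$ of $\Sigma$ on one of the two tangent spheres of radius $w(x)$. Thus $\dist_M(x,y)<4t$. By (1), $\cB_{s/4}(x)$ is a graph whose curvature is much smaller than $1/w(x)$. It meets these spheres only at $x$, so it does not contain $y$.

Finally, (3) follows from Lemma \ref{l:tube}, since the Gauss curvature of $\Sigma$ is at least $-|A|^2/2-C$.
\end{proof}

\part{The curvature bounds}\label{p:three}

In this part we combine the second sheet of Lemma \ref{l:Z} with the cutoff $\phi$. The distance to the second sheet is a positive supersolution away from $Z$, and this gives a stability inequality there. A logarithmic cutoff removes $Z$ at a cost of $CE/\Lambda$. This cost is what produces the exponential in Theorem \ref{t:main}.

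\section{Positive Ricci curvature}

Assume that $\Ric\ge\kappa>0$ and $\Lambda\ge C_2E$, and keep the notation of Section \ref{s:second}. Set
\[
U=\{x\in\Sigma\ |\ w(x)<2t\ \text{ and }\ \dist_\Sigma(x,Z)>2s\}.
\]
The next lemma needs no curvature bound on the second sheet. This is why the set $Z$ can be removed by an intrinsic cutoff, whose cost does not involve the number of sheets passing near $Z$.

\begin{Lem}\label{l:distance}
Every Lipschitz function $\psi$ with compact support in $U$ satisfies
\[
\frac\kappa4\int_\Sigma\psi^2\le\int_\Sigma|\nabla\psi|^2 .
\]
\end{Lem}

\begin{proof}
For $x\in U$, set $h(x)=\dist_M\big(x,\Sigma\setminus\cB_{s/8}(x)\big)$. By embeddedness and Lemma \ref{l:Z}(2), we have $0<h<4t$. By Lemma \ref{l:Z}(1), points of $\cB_{s/4}(x)\setminus\cB_{s/16}(x)$ have distance at least $s/32$ from $x$ in $M$, and this is much larger than $t$. Consequently, near $x$ the function $h$ is the distance to the fixed set $\Sigma\setminus\cB_{s/8}(x)$, and this distance is attained at interior points of that set. In particular, $h$ is locally Lipschitz.

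Fix $x$ and a nearest point $y$. Let $\gamma:[0,h]\to M$ be the minimizing geodesic from $y$ to $x$. It is normal to $\Sigma$ at $y$. Choose parallel orthonormal fields $E_1,E_2$ normal to $\gamma$ and an angle $\theta\in[0,\pi/2]$ so that
\[
e_1=E_1,\qquad e_2=\cos\theta\,E_2+\sin\theta\,\gamma'
\]
is an orthonormal basis of $T_x\Sigma$. At $y$, the fields $E_1,E_2$ span $T_y\Sigma$.

Put $\beta=(1+\cos\theta)/2$. For $v=(v_1,v_2)$ near zero, define
\[
\bar h\big(\exp^\Sigma_x(v_1e_1+v_2e_2)\big)=\dist_M\big(\exp^\Sigma_x(v_1e_1+v_2e_2),\ \exp^\Sigma_y(\beta v_1E_1+\beta v_2E_2)\big).
\]
Then $\bar h$ is smooth and $\bar h\ge h$. At $x$ we have $\bar h=h$ and $|\nabla\bar h|=\sin\theta$.

Apply the second variation formula for length to the fields $f_1E_1$ and $f_2E_2$ along $\gamma$. Here $f_1$ goes linearly from $\beta$ to $1$, and $f_2$ goes linearly from $\beta$ to $\cos\theta$. When the two formulas are added, the boundary terms are multiples of the mean curvature of $\Sigma$ at $x$ and at $y$, so they vanish. We get
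\[
\Delta\bar h(x)\le\frac{(1-\cos\theta)^2}{2h}-\kappa h+Ch\,(1-\cos\theta).
\]
Since $(1-\cos\theta)^2\le1-\cos\theta\le\sin^2\theta$, it follows that at $x$
\[
\frac{\Delta\bar h^{1/4}}{h^{1/4}}=\frac{\Delta\bar h}{4h}-\frac3{16}\frac{|\nabla\bar h|^2}{h^2}
\le-\frac\kappa4+\Big(\frac18+Ch^2-\frac3{16}\Big)\frac{|\nabla\bar h|^2}{h^2}\le-\frac\kappa4 .
\]
The last step uses that $h<4t$ is small. Thus $\Delta h^{1/4}\le-\frac\kappa4h^{1/4}$ on $U$ in the barrier sense, and the lemma follows from \eqref{e:hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We will show that $\Lambda\le CE$. We may assume that $\Lambda\ge C_2E$. Let $d=\dist_\Sigma(\cdot,Z)$ and define
\[
\chi=\begin{cases}
0&\text{if }d\le3s,\\[2pt]
\dfrac{\log(d/3s)}{\log(\sqrt s/3s)}&\text{if }3s\le d\le\sqrt s,\\[8pt]
1&\text{if }d\ge\sqrt s .
\end{cases}
\]
Summing Lemma \ref{l:Z}(3) over dyadic shells and using \eqref{e:small}, we get
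\[
\int_\Sigma|\nabla\chi|^2\le\frac{CE}{\log(1/s)}\le\frac{CE}{\Lambda},\qquad \Area\{\chi<1\}\le CEs\le\frac{a_0}2 .
\]
The function $\phi\chi$ has compact support in $U$. By Lemma \ref{l:distance} and \eqref{e:phi},
\[
\frac{\kappa\,a_0}8\le\frac\kappa4\int_\Sigma\phi^2\chi^2\le2\int_\Sigma|\nabla\phi|^2+2\int_\Sigma|\nabla\chi|^2\le\frac{CE}{\Lambda}.
\]
Hence $\Lambda\le CE$. By \eqref{e:E} and the area bound \eqref{e:area}, $E\le C(g+1)$. Therefore
\begin{equation}\label{e:final}
\min_\Sigma w\ge e^{-C(g+1)},
\end{equation}
and the theorem follows from \eqref{e:wbounds}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For (2), recall that a two-sided $\Sigma$ has $\Ind(\Sigma)\ge1$. Caniato \cite{Ca} proved that $g\le8\Ind(\Sigma)$ for closed connected orientable two-sided minimal surfaces in positive Ricci curvature. Now apply Theorem \ref{t:main}.

For (1), by the collar lemma it suffices to prove the following: if $[-4T,4T]\times\mathbf S^1$ is conformally embedded in $\Sigma$ with noncontractible circles, then $T\le C(g+1)$. Passing to the universal cover of $M$ changes $T$ and $g+1$ by bounded factors. So we can assume that $M$ is simply connected, and then $\lambda_1(\Sigma)\ge\kappa/2$ by \cite{CW}.

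Consider the function on the cylinder that is supported in $[0,4T]\times\mathbf S^1$, equals one on $[T,3T]\times\mathbf S^1$, and is linear on the two remaining intervals. Consider also its mirror image. These two functions have disjoint interiors of supports, and each has energy $4\pi/T$. At least one of them has Rayleigh quotient at least $\lambda_1(\Sigma)$. If $T\ge C$, this gives a subcylinder of area at most $a_0$, which we write as $[-T,T]\times\mathbf S^1$.

Let $a(\tau)$ be the area of $[-\tau,\tau]\times\mathbf S^1$, and let $L(\tau)$ be the length of $\{\tau\}\times\mathbf S^1$. By the Cauchy--Schwarz inequality and \eqref{e:iso},
\[
a'(\tau)\ge\frac{L(\tau)^2+L(-\tau)^2}{2\pi}\ge c\,a(\tau).
\]
Thus $a(1)\le a_0\,e^{-c(T-1)}$, and one of the circles has length at most $Ce^{-cT}$. By Proposition \ref{p:reg}, a noncontractible curve has length at least $c\min w$. Now \eqref{e:final} gives $T\le C(g+1)$.
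\end{proof}

\section{Proof of Theorem \ref{t:general}}

In this section the constants may also depend on the area bound $A_0$.

We use a regularity theorem of Wickramasekera \cite[Theorem 18.1]{Wi}. It says that a stationary integral $2$-varifold in a $3$-manifold is supported on a smooth embedded surface, provided that its regular part is stable and it has no classical singularities. Near a \emph{classical singularity}, the support is a finite union of $C^{1,\alpha}$ surfaces with a common boundary curve, meeting only along that curve. At the points of the curve, the tangent cone is a union of half-planes with a common edge, not all in one plane.

\begin{proof}
The proof has three steps. We first find domains $\Omega_j\subset\Sigma_j$ of definite area that are almost stable and have short boundary. We then take their varifold limit. Last, we use embeddedness to rule out classical singularities.

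By \eqref{e:wbounds} and \eqref{e:E}, the hypothesis gives $\Lambda_j/E_j\to\infty$. So Section \ref{s:second} applies for large $j$. We omit the index $j$ where possible, and $o(1)$ refers to $j\to\infty$.

\medskip
\emph{Step 1: The almost stable domains.}
Set
\[
U'=\{x\in\Sigma\ |\ w(x)<2t\ \text{ and }\ \dist_M(x,Z)>3s\}.
\]
If $x\in U'$, then Lemma \ref{l:Z}(1) applies at every point of $\Sigma$ within distance $s$ of $x$ in $M$. Hence each other sheet of $\Sigma$ that passes within $Ct$ of $x$ is a normal graph over $\cB_{cs}(x)$. By Lemma \ref{l:Z}(2), there is at least one such sheet.

The height $k_i>0$ of such a graph satisfies $|\nabla^mk_i|\le Cs^{-m}k_i$ for $m=1,2$, by the Harnack inequality and elliptic estimates. The minimal graph equation and $t=s^4$ then give
\[
\big|\Delta k_i+\big(|A|^2+\Ric(\nn,\nn)\big)k_i\big|\le C\,s^{-3}k_i^2\le C\,s\,k_i .
\]
Let $k(x)$ be the least $\tau>0$ for which one of the points $\exp_x(\pm\tau\nn)$ lies on $\Sigma$. Locally on $U'$, the function $k$ is the minimum of finitely many $k_i$. So it is a supersolution in the barrier sense, and \eqref{e:hardy} gives
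\begin{equation}\label{e:almost}
\int_\Sigma\big(|A|^2+\Ric(\nn,\nn)-Cs\big)\psi^2\le\int_\Sigma|\nabla\psi|^2
\end{equation}
for all Lipschitz $\psi$ with compact support in $U'$.

By the area bound and monotonicity, $\Area(\Sigma\cap B_\rho(z))\le C\rho^2$ for all $z$ and $\rho$. Let $\chi'$ be the logarithmic cutoff in $\dist_M(\cdot,Z)$ that vanishes up to distance $4s$ and equals one beyond distance $\sqrt s$. As before,
\[
\int_\Sigma|\nabla\chi'|^2\le CE/\Lambda\qquad\text{and}\qquad\Area\{\chi'<1\}\le CEs .
\]
Smoothing $\phi\chi'$ and using \eqref{e:phi}, we get a smooth function $f:\Sigma\to[0,1]$ with compact support in $U'$ such that
\[
\Area\{f=1\}\ge a_0/2\qquad\text{and}\qquad\int_\Sigma|\nabla f|^2=o(1).
\]

Choose integers $m=m_j\to\infty$ so slowly that $m^2\int|\nabla f|^2\to0$. There is an interval $[\alpha,\alpha+2/m]\subset(0,1)$ whose preimage under $f$ has area at most $C/m$. By the coarea formula, there is a regular value $\tau\in(\alpha+1/m,\alpha+2/m)$ such that $\Omega=\{f>\tau\}$ satisfies
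\begin{equation}\label{e:Omega}
\Area(\Omega)\ge a_0/2\qquad\text{and}\qquad\operatorname{Length}(\partial\Omega)\le m\int_\Sigma|\nabla f|=o(1).
\end{equation}
The function $\tilde f=\min\{1,m(f-\alpha)_+\}$ equals one on $\Omega$ and has energy $o(1)$. Outside $\Omega$, it is nonzero only on a set of area $o(1)$. Taking $\psi=\tilde f\zeta$ in \eqref{e:almost}, we obtain for each fixed $\zeta\in C^1(M)$
\begin{equation}\label{e:almost2}
\int_{\Omega_j}\big(|A|^2+\Ric(\nn,\nn)\big)\zeta^2\le\int_{\Omega_j}|\nabla\zeta|^2+o(1).
\end{equation}
In particular, $\int_{\Omega_j}|A|^2\le C$.

\medskip
\emph{Step 2: The limit.}
By \eqref{e:Omega} and Allard's compactness theorem \cite{Al}, a subsequence of the $\Omega_j$ converges to a nonzero stationary integral varifold $V$. The integral of $|A|^2\zeta^2$ is lower semicontinuous under this convergence, since the boundary lengths go to zero; see \cite{Hu}, \cite{Ma}. The multiplicity of $V$ is locally constant on its regular part. Hence \eqref{e:almost2} shows that the regular part satisfies \eqref{e:stable} for all compactly supported $\zeta$.

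After passing to a further subsequence, the measures $|A|^2\,d\Area$ on $\Omega_j$ converge to a finite measure $\mu$.

\medskip
\emph{Step 3: There are no classical singularities.}
Suppose that there is one. On its singular curve, choose a point that is not an atom of $\mu$. Rescale about this point and pass to a diagonal sequence. We get embedded minimal surfaces, still called $\Omega_j$, in metrics that converge to the Euclidean one. They converge to a union $\mathbf C$ of half-planes with common edge the $x_1$-axis, not all in one plane.

Let $Q=\{|x_1|\le1,\ x_2^2+x_3^2\le1\}$. We can arrange that $\partial\Omega_j\cap Q$ has length $o(1)$. Since the point is not an atom and $\mathbf C$ is invariant in the $x_1$-direction, we can also arrange that
\begin{equation}\label{e:flat}
\int_{\Omega_j\cap Q}\big(|A|^2+\langle\nn,\partial_1\rangle^2\big)=o(1).
\end{equation}

Let $\zeta=\zeta(x_2,x_3)$ be smooth with compact support in the unit disk. Apply the divergence theorem to $\zeta\nabla x_1$ between two planes $\{x_1=\text{const}\}$. By \eqref{e:flat}, the integral of $\zeta|\nabla x_1|$ over the slice $\Omega_j\cap\{x_1=a\}$ is independent of $a$ up to $o(1)$. Consequently the slices, weighted by $|\nabla x_1|$, converge to the cross-section of $\mathbf C$, for any choice of regular values $a=a_j$.

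By the coarea formula, we can choose $a_j$ so that the slice in $Q$ misses $\partial\Omega_j$ and the integral of $|A|+|\langle\nn,\partial_1\rangle|$ along it is $o(1)$. The normal $\nn$ then oscillates by $o(1)$ along each component of the slice.

The components on which $|\langle\nn,\partial_1\rangle|$ is somewhere at least $1/2$ have total length $o(1)$. On each other component, the tangent direction $\nn\times\partial_1/|\nn\times\partial_1|$ oscillates by $o(1)$. Such a component cannot close up or end inside the disk, so it is $o(1)$-close to a chord of the unit disk.

Every limit chord that enters the open disk lies in the cross-section of $\mathbf C$, and so is a diameter. The cross-section is the union of these diameters. The components of a slice are disjoint, because $\Omega_j$ is embedded. Two distinct diameters cross, so there can be only one. Thus $\mathbf C$ is a plane, which is a contradiction.

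\medskip
By Wickramasekera's theorem, the support of $V$ is a smooth closed embedded minimal surface. It is stable by Step 2, and it lies in the Hausdorff limit of a subsequence of the $\Sigma_j$. This proves the first claim. The second claim follows by contradiction, using that $\sup|A|\le C+C/\iota(\Sigma)$.
\end{proof}

\appendix
\renewcommand{\thesection}{A}
\section{Standard facts}

We collect here the known results used above.

\emph{The isoperimetric inequality}, \cite{HS}. There exist $a_0,c>0$, depending only on $M$, so that every domain $\Omega\subset\Sigma$ with $\Area(\Omega)\le a_0$ satisfies
\begin{equation}\label{e:iso}
\operatorname{Length}(\partial\Omega)^2\ge c\,\Area(\Omega).
\end{equation}

\emph{Small total curvature}, \cite{CS}; see also \cite[Chapter 2]{CM6}. There exists $\epsilon_0>0$ so that, for $s\le r_0$,
\begin{equation}\label{e:eps}
\int_{\cB_s(x)}|A|^2<\epsilon_0\quad\Longrightarrow\quad\sup_{\cB_{s/2}(x)}|A|\le1/s .
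\end{equation}

\emph{The area bound}, \cite{CW}, \cite{YY}. Suppose that $\Ric\ge\kappa>0$. The preimage $\tilde\Sigma$ of $\Sigma$ in the universal cover of $M$ is orientable and connected. Its genus $\tilde g$ is at most $C(g+1)$, since the cover is finite. It satisfies $\lambda_1(\tilde\Sigma)\ge\kappa/2$ and $\lambda_1(\tilde\Sigma)\Area(\tilde\Sigma)\le8\pi(\tilde g+1)$. Hence
\begin{equation}\label{e:area}
\Area(\Sigma)\le C(g+1).
\end{equation}

\emph{Supersolutions.} Let $v>0$ be locally Lipschitz on an open set $U\subset\Sigma$, and let $P$ be continuous. If $\Delta v\le Pv$ in the barrier sense, then the same inequality holds in the sense of distributions. Testing against $\psi^2/v$, where $\psi$ is Lipschitz with compact support in $U$, gives
\begin{equation}\label{e:hardy}
-\int P\,\psi^2\le\int|\nabla\psi|^2 .
\end{equation}
When $U=\Sigma$, testing against $1/v$ gives
\begin{equation}\label{e:logint}
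\int_\Sigma|\nabla\log v|^2\le\int_\Sigma P .
\end{equation}

The last fact is a version of a classical area estimate of Fiala and Hartman. Let $K^-$ be the negative part of the Gauss curvature $K$.

\begin{Lem}\label{l:tube}
If $Z\subset\Sigma$ is finite and $\rho>0$, then
\[
\Area(\cT_\rho(Z))\le\rho^2\Big(\pi\,\#Z+\frac12\int_\Sigma K^-\Big).
\]
\end{Lem}

\begin{proof}
Consider a unit speed geodesic starting at a point of $Z$. Follow it for as long as it minimizes the distance to $Z$ and has length at most $\rho$, say up to time $T$. The polar area element $J$ along it satisfies $J''=-KJ$, with $J(0)=0$ and $J'(0)=1$. So $J(\tau)\le\tau\big(1+\int_0^TK^-J\big)$ for $\tau\le T$, and hence
\[
\int_0^TJ\le\frac{\rho^2}2\Big(1+\int_0^TK^-J\Big).
\]
Up to a set of measure zero, these segments cover $\cT_\rho(Z)$ exactly once. Integrating over the initial directions and summing over $Z$ gives the lemma.
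\end{proof}

\end{document}
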